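\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{re}[thm]{Remark}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\by}{\mathbf{y}}

\begin{document}

\title{Bounded strength and an Elekes--Szab\'o theorem of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complex polynomial in $n$ variables has $O(N^{n-1})$ zeros on a Cartesian
product of $N$-element sets. We prove that at all but $O(N^{n-d+\eps})$ of
these zeros, its tensor of mixed $d$-th derivatives has bounded strength.
The bound on the strength depends only on $d$ and $\eps$, not on the degree
or the number of variables, and the exponent $n-d$ is optimal. We also
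determine the holomorphic functions whose mixed $d$-th derivatives have
bounded strength. Together, these results give an Elekes--Szab\'o theorem
for arbitrary varieties in which the power saving is as large as one
pleases.
\end{abstract}

\maketitle

\section{Introduction and main theorem}

An {\em $N$-grid} in $\CC^n$ is a product $A_1\times\dots\times A_n$ of
subsets of $\CC$ with at most $N$ elements each. By the Schwartz--Zippel
lemma, a variety of dimension $m$ contains $O(N^m)$ points of an $N$-grid.
Elekes and Szab\'o \cite{ES} discovered that the exponent can be lowered a
little unless the variety comes from an algebraic group. For one particular
grid, much more is known: Birch \cite{Birch} and Schmidt \cite{Schmidt}
showed that an integral form of degree $d$ and high strength has
$O(N^{n-d})$ zeros in $\{1,\dots,N\}^n$.

We show that a saving of this size requires neither the integers nor a
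bound on the degree. The invariant that governs it is the strength of a
tensor of derivatives. Bik, Draisma, and Eggermont \cite{BDE} proved that
every non-trivial functorial algebraic condition on tensors of a fixed
order forces bounded strength. We find that containing many points of a
grid does so too, and we then integrate the resulting differential
condition.

\subsection{Mixed derivatives and their strength}
Following \cite{BDE}, the {\em strength} $S(q)$ of a tensor
$q\in W_1\otimes\dots\otimes W_e$ is the least $s$ for which
\begin{equation}\label{eq:Decomp}\tag{*}
q=a_1\otimes b_1+\dots+a_s\otimes b_s,\qquad
a_i\in\bigotimes_{k\in J_i}W_k,\quad b_i\in\bigotimes_{k\notin J_i}W_k,
\end{equation}
with $\emptyset\neq J_i\subsetneq[e]$. It is also called the partition rank
\cite{Naslund}. For $e=1$ only the empty sum is available, so a nonzero
vector has infinite strength. The {\em collective strength} of a list of
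tensors is the least strength of a non-trivial linear combination of them;
it is infinite for the empty list.

Fix $d\geq2$ and pairwise disjoint sets $I_1,\dots,I_d\subseteq[n]$, which
we call {\em blocks}. They need not cover $[n]$. Put $V_k:=\CC^{I_k}$, and
write $x^k\in V_k$ for the part of $x\in\CC^n$ in the $k$-th block. For a
function $f$ holomorphic near $x$ and $e\in[d]$, we define
\[
D_ef(x):=\left(\frac{\partial^ef}{\partial x_{i_1}\cdots\partial x_{i_e}}(x)
\right)_{i_1\in I_1,\dots,i_e\in I_e}\in V_1^*\otimes\dots\otimes V_e^*.
\]

\subsection{Envelopes and special varieties}
Call a function {\em split} if it is a sum of $d$ holomorphic functions,
the $k$-th of which does not depend on $x^k$. A holomorphic function $\phi$
on a non-empty open subset of $\CC^n$ is an {\em envelope with $c$
parameters} if there are a holomorphic function $G(x,\tau)$, split for each
fixed $\tau\in\CC^c$, and a holomorphic map $x\mapsto\tau(x)$ such that
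\[
\phi(x)=G(x,\tau(x))\quad\text{and}\quad
\frac{\partial G}{\partial\tau}(x,\tau(x))=0 .
\]
Here $G$ is defined on a product of open sets containing the graph of
$\tau$.

Now let $X\subseteq\CC^n$ be an irreducible variety. If $I\subseteq[n]$
indexes a transcendence basis of $\CC(X)$, then on $X$ each coordinate
$x_j$ with $j\notin I$ is an algebraic function of $(x_i)_{i\in I}$. We say
that $X$ is {\em $(d,c)$-special} if, for all such $I$ and $j$ and every
choice of $d$ blocks inside $I$, some local branch of this function is an
envelope with at most $c$ parameters.

\subsection{Examples}

\begin{ex}\label{ex:Composite}
If $g=(g_1,\dots,g_c)$ is a tuple of split functions and $\Phi$ is
holomorphic, then $\Phi\circ g$ is locally an envelope with $c$ parameters:
take
\[ G(x,\tau)=\Phi(\tau)+\nabla\Phi(\tau)\cdot(g(x)-\tau),\qquad \tau(x)=g(x). \]
With $c=1$ this covers the functions $\Phi(u_1(x_1)+\dots+u_n(x_n))$ that
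appear in the Elekes--Szab\'o theorem. For instance, the hypersurface
$x_0=(x_1+\dots+x_n)^d$ contains $\lfloor N/n\rfloor^n$ points of a
suitable $N$-grid, so it admits no power saving at all. \hfill$\clubsuit$
\end{ex}

\begin{ex}\label{ex:Sharp}
Let $T(x^1,\dots,x^d)$ be a multilinear form with integer coefficients. It
takes $O_T(N^d)$ values on $\{1,\dots,N\}^n$. Hence for some $b$ the
polynomial $f=T-b$ has $\gg_T N^{n-d}$ zeros on this grid. At every point
we have $D_df=T$, and the strength of $T$ can be as large as we like.
\hfill$\clubsuit$
\end{ex}

\subsection{Main theorem for varieties}
By the degree of a variety we mean the sum of the degrees of its
irreducible components.

\begin{thm}\label{thm:Variety}
Fix $d\geq2$ and $\eps\in(0,1]$. There exists a $c$, depending only on $d$
and $\eps$, with the following property. Every variety $X\subseteq\CC^n$ of
dimension $m$ and degree at most $\Delta$ has a closed subvariety
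$X^{\mathrm{sp}}$ of degree at most $C$, all of whose irreducible
components are $(d,c)$-special, such that
\[ |(X\setminus X^{\mathrm{sp}})\cap A|\leq C\,N^{m-(d-1)+\eps} \]
for all $N\geq 1$ and all $N$-grids $A$. The constant $C$ depends only on
$n,\Delta,d,\eps$.
\end{thm}

So outside special subvarieties, the Schwartz--Zippel bound improves by any
prescribed power of $N$. The theorem is a statement about high dimensions:
by Example~\ref{ex:Composite}, every irreducible variety of dimension at
most $c$ is $(d,c)$-special. Also, we do not claim that every special
variety contains many points of some grid.

Theorem~\ref{thm:Variety} combines a counting theorem and a structure
theorem. We state these next.

\subsection{Main theorem for polynomials}
Put $r(d,\eps):=(24d/\eps)^{d+1}$.

\begin{thm}\label{thm:Poly}
Fix $d\geq2$ and $\eps\in(0,1]$, and let $f\in\CC[x_1,\dots,x_n]$ have
degree at most $\Delta$. Then for every choice of blocks and every $N$-grid
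$A$ we have
\[
\#\{x\in A\mid f(x)=0,\ S(D_df(x))>r(d,\eps)\}\leq C\,N^{n-d+\eps},
\]
where $C$ depends only on $n,\Delta,d,\eps$.
\end{thm}

By Example~\ref{ex:Sharp}, the number $n-d$ cannot be lowered.

\subsection{Main theorem for holomorphic functions}

\begin{thm}\label{thm:Holo}
Let $\phi$ be holomorphic on a non-empty open set $\Omega\subseteq\CC^n$.
\begin{itemize}
\item[(a)] If $\phi$ is an envelope with $c$ parameters, then
$S(D_d\phi(x))\leq 2^dc$ for all $x\in\Omega$.
\item[(b)] If $S(D_d\phi(x))\leq s$ for all $x\in\Omega$, then on some
non-empty open subset of $\Omega$ the function $\phi$ is an envelope with
at most $2^{d+1}s$ parameters.
\end{itemize}
\end{thm}

Recall from \cite{BDE} that a closed subset of $T^d$ is a choice of a
Zariski-closed subset in each $d$-fold tensor product of finite-dimensional
spaces, compatible with linear maps between the factors. The theorem for
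ordinary tensors in \cite{BDE} says that the strength is bounded on every
proper closed subset of $T^d$. Part (b) therefore yields a version of that
theorem in which no degree occurs.

\begin{cor}
For every closed $Y\subsetneq T^d$ there exists a $c$ such that any
holomorphic function $\phi$, in any number of variables, with
$D_d\phi(x)\in Y(V_1^*,\dots,V_d^*)$ for all $x$ is an envelope with at
most $c$ parameters near each point of a dense open set. \hfill$\square$
\end{cor}

\subsection{A version for systems}
The proof of Theorem~\ref{thm:Poly} passes through systems of equations.
Consider polynomials $F=(F_1,\dots,F_R)$ with assigned {\em orders}
$d_1,\dots,d_R\in\{0,\dots,d\}$; these need not be their degrees. For
$r\geq0$, a point $x$ is {\em $r$-regular} for $F$ if, for each $e\in[d]$,
the tensors $D_eF_i(x)$ with $d_i\geq e$ have collective strength greater
than $r$. For $e=1$ this means that they are linearly independent. In the
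following theorem we also allow $d=0,1$.

\begin{thm}\label{thm:System}
Let $t\geq2$ be an integer, and put $\theta:=(1-1/t)^2$ and
$r_d(R):=d^2R(2t)^{d+1}$. Suppose that the $F_i$ have degree at most
$\Delta$. Then every $N$-grid contains at most
\[ C\,N^{n-\theta(d_1+\dots+d_R)} \]
common zeros of the $F_i$ that are $r_d(R)$-regular. The constant $C$
depends only on $n,\Delta,R,d,t$.
\end{thm}

\subsection{Two applications}
In both applications, the number of variables required does not depend on
the degree.

\begin{cor}\label{cor:Sums}
Let $g\in\CC[x_1,\dots,x_d]$ satisfy $\partial_1\cdots\partial_dg\neq0$,
and let $m\geq r(d,\eps)+d$. Then for every finite $A\subseteq\CC$ and
every $b\in\CC$, the equation $g(u_1)+\dots+g(u_m)=b$ has
$O(|A|^{dm-d+\eps})$ solutions with $u_i\in A^d$. In particular, the
$m$-fold sumset of $g(A^d)$ has $\gg|A|^{d-\eps}$ elements. The implied
constants depend only on $d,\eps,m$, and $\deg g$.
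\end{cor}

\begin{cor}\label{cor:Doubling}
Let $f\in\CC[x_1,\dots,x_n]$ have degree $\delta\geq d$, and suppose that
the partial derivatives of its leading form define a variety of codimension
at least $r(d,\eps)+d$ in $\CC^n$. If $A\subseteq\CC$ is finite and
$|A+A|\leq K|A|$, then $f$ has $O(K^{nd^2}|A|^{n-d+\eps})$ zeros in $A^n$.
The implied constant depends only on $n,\delta,\eps$.
\end{cor}

\subsection{Relation to previous work}
Bays and Breuillard \cite{BaysBreuillard} classified the varieties that
admit no power saving on grids; for the other varieties their theorem gives
some positive saving. For surfaces in $\CC^3$, the saving $1/6$ is obtained
in \cite{RSZ}, and the saving $2/7$ for real grids in \cite{SolymosiZahl}.
Arbitrarily large exponents are known for particular expressions, such as
iterated sums of products \cite{BRN} and iterated sums of values of highly
convex functions \cite{HRR,BHR}. Corollary~\ref{cor:Sums} is a result of
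that kind. We know of no published theorem that gives such savings for
general varieties.

For $d=2$, the exponent in Theorem~\ref{thm:Poly} is the one suggested by
the semi-algebraic Zarankiewicz theorem of \cite{FPSSZ}. That theorem and
its hypergraph versions \cite{Do,TidorYu} assume that large complete
subgraphs are absent, which fails already in Example~\ref{ex:Sharp}. For
intervals of integers and non-singular leading forms, bounds like that of
Corollary~\ref{cor:Doubling} are due to Heath-Brown \cite{HB} for $d=3$ and
to Marmon \cite{Marmon} for $d=4$. For $\delta=d$, the work of Birch
\cite{Birch} needs far fewer variables than we do and gives asymptotic
formulas.

Our proof borrows several ideas. Cutting each factor of a grid separately
is the method of \cite{SolymosiZeeuw}, and counting only tuples of nearby
points is the proximity method of \cite{SolymosiZahl}. We use H\"older's
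inequality as in the K\H{o}v\'ari--S\'os--Tur\'an theorem, and its
iteration takes the place of Weyl differencing in \cite{Birch,Schmidt}.
That the Leibniz rule at most doubles the strength is used in \cite{BDE}.
The main new step is an induction on systems, in which each repetition of a
block gains almost a factor $N$ per equation and preserves high strength.
Theorem~\ref{thm:Holo} is an analogue of the classical fact that a function
whose Hessian has constant rank $c$ is locally the envelope of a
$c$-parameter family of affine functions.

\subsection{Organisation}
Theorems~\ref{thm:System} and~\ref{thm:Poly} are proved in
Section~\ref{sec:Poly}, Theorem~\ref{thm:Holo} in Section~\ref{sec:Holo},
and Theorem~\ref{thm:Variety} in Section~\ref{sec:Variety}. An explicit
value of $c$ is recorded in Remark~\ref{re:Explicit}.
Section~\ref{sec:Appl} contains the proofs of the two applications.

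\section{Proof for polynomials}\label{sec:Poly}

We first establish three lemmas. We then prove Theorem~\ref{thm:System} by
induction on $d$ and deduce Theorem~\ref{thm:Poly}.

\subsection{Families}
The following lemma is standard. Its second assertion follows from the
first by induction on the dimension, using B\'ezout's inequality and slices
on which one coordinate is constant.

\begin{lm}\label{lm:SZ}
Let $W\subseteq P\times\CC^m$ be constructible, where $P$ is a variety.
Then the Zariski closures of the fibres $W_p\subseteq\CC^m$ have bounded
degree. Moreover, for $L\geq1$, each $L$-grid contains $O(L^{\dim W_p})$
points of $W_p$, uniformly in $p$. \hfill$\square$
\end{lm}

By Chevalley's theorem, the tensors of strength at most $s$ form a
constructible set. All exceptional sets below are therefore constructible,
and they are fibres of finitely many constructible families once the number
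of variables and the number and degrees of the polynomials are fixed. The
parameters are the coefficients of the polynomials and the coordinates that
are held fixed. Hence Lemma~\ref{lm:SZ} applies to them with uniform
constants.

\subsection{Boxes}
We use two known results.
\begin{itemize}
\item[(i)] For any set of at most $N$ points in $\RR^2$ and any integer
$\rho$ with $1\leq\rho^2\leq N$, there is a nonzero real polynomial $g$ of
degree $O(\rho)$ such that each connected component of $\{g\neq0\}$
contains at most $N/\rho^2$ of the points \cite[Theorem 4.1]{GuthKatz}; see
also \cite{KMS}.
\item[(ii)] Let $Y\subseteq\RR^a$ be a real variety of dimension $b$
defined by polynomials of degree at most $\Delta$. For any $s$ real
polynomials of degree at most $\rho$, where $\rho\geq1$, the subsets of $Y$
on which they have prescribed signs in $\{-,0,+\}$ have
$O_{a,s,\Delta}(\rho^b)$ connected components in total
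\cite[Theorem 1.1]{BaroneBasu}.
\end{itemize}

\begin{lm}\label{lm:Boxes}
Let $A_1\times\dots\times A_m$ be an $N$-grid and let $\rho$ be a positive
integer with $\rho^2\leq N$. For each $i$ there is a partition of $\CC$
into $O(\rho^2)$ cells, each containing at most $N/\rho^2$ points of $A_i$,
such that the following holds. Call a product of cells, one from each
partition, a {\em box}. Then every variety $Y\subseteq\CC^m$ of dimension
at most $k$ and degree at most $\Delta$ meets $O_{m,\Delta}(\rho^{2k})$
boxes.
\end{lm}

\begin{proof}
Identify $\CC$ with $\RR^2$ and choose a squarefree polynomial $g_i$ for
$A_i$ as in (i). Let $g_i'$ be its derivative in a general direction, so
that $g_i$ and $g_i'$ are coprime. The {\em coarse cells} are the connected
components of the three sets
\[ \{g_i\neq0\},\qquad \{g_i=0,\ g_i'\neq0\},\qquad \{g_i=g_i'=0\}. \]
By (ii) there are $O(\rho^2)$ of them. Those of the third kind are points.
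Those of the second kind are smooth curves on which the projection along
the chosen direction is an immersion into $\RR$, so they are open arcs.
Along each arc, mark every $\lceil N/\rho^2\rceil$-th point of $A_i$. This
marks at most $\rho^2$ points in total. Cut each arc into its marked points
and the remaining open subarcs. These pieces, together with the coarse
cells of the first and third kind, are the cells. Each contains at most
$N/\rho^2$ points of $A_i$.

We bound the number of boxes that meet $Y$ by induction on $k$. The case
$k=0$ is clear, and we may assume that $Y$ is irreducible. Let $H$ be the
union of the hyperplanes $\{y_i=p\}$, where $y_i$ is a coordinate that is
not constant on $Y$ and $p$ is a marked point for $A_i$. Then $Y\cap H$ is
a union of at most $m\rho^2$ varieties of dimension less than $k$ and
degree at most $\Delta$. By induction it meets $O(\rho^{2k})$ boxes.

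The set $Y$ is a real variety of dimension at most $2k$, defined by
polynomials of degree at most $\Delta$. Apply (ii) to the $2m$ polynomials
$g_i(y_i),g_i'(y_i)$. This partitions $Y$ into $O(\rho^{2k})$ connected
semi-algebraic sets $K$, each of which is path-connected and lies in a
product of coarse cells. If $K$ misses $H$, then it lies in a single box.
Otherwise, given $y\in K$, follow a path in $K$ from $y$ until it first
reaches a point $y'\in H$. For each $i$, either $y_i$ and $y_i'$ lie in the
same cell, or $y_i'$ is marked and $y_i$ lies in one of the two adjacent
subarcs. So the box of $y'$ leaves at most $3^m$ possibilities for the box
of $y$. Hence the sets $K$ that meet $H$ together meet $O(\rho^{2k})$
boxes.
\end{proof}

\subsection{Derivative}
The next lemma says that a tensor-valued map whose derivative has high
strength rarely takes values of low strength.

\begin{lm}\label{lm:Derivative}
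Let $e\geq1$, let $U$ be a vector space, and let
$\Psi\colon U\to W_1\otimes\dots\otimes W_e$ be a polynomial map. Regard
$d\Psi(y)$ as a tensor in $U^*\otimes W_1\otimes\dots\otimes W_e$. Then for
all integers $s,c\geq0$ the set
\[ \{y\in U\mid S(\Psi(y))\leq s,\ S(d\Psi(y))>2s+c\} \]
is empty or has codimension greater than $c$.
\end{lm}

\begin{proof}
Suppose that this set contains a smooth, irreducible, locally closed $Y$ of
codimension at most $c$. There are finitely many choices of the sets $J_i$
in~\eqref{eq:Decomp}. For one of them, the variety of all $(y,a,b)$ with
$y\in Y$ and $\Psi(y)=\sum_ia_i\otimes b_i$ dominates $Y$. By generic
smoothness it has a holomorphic section $y\mapsto(a(y),b(y))$ near some
$y_0\in Y$. On the tangent space $T_{y_0}Y$ we then have
\[ d\Psi(y_0)=\sum_i\bigl(da_i\otimes b_i+a_i\otimes db_i\bigr). \]
Extend the linear maps $da_i,db_i$ from $T_{y_0}Y$ to $U$. The right-hand
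side becomes a tensor of strength at most $2s$. Its difference with
$d\Psi(y_0)$ lies in $(T_{y_0}Y)^\perp\otimes W_1\otimes\dots\otimes W_e$,
and so has strength at most $c$. Hence $S(d\Psi(y_0))\leq2s+c$, a
contradiction. For $e=1$ the sums are empty and the same argument applies.
\end{proof}

\subsection{Induction}
We now start the proof of Theorem~\ref{thm:System}. Implied constants may
depend on $n,\Delta,R,d,t$, and we may assume $\Delta\geq1$. If all orders
are zero, and in particular if $d=0$, then the bound is trivial. So let
$d\geq1$ and assume that the theorem holds for $d-1$ and any number of
equations. We discard the equations of order zero; this is harmless, since
$r_d(R)$ increases with $R$. Thus $R\geq1$ and all $d_i\geq1$. Put
\[ w:=d_1+\dots+d_R,\qquad c:=dRt^2,\qquad r':=r_{d-1}(Rt). \]
From the formula for $r_d(R)$ and from $w\leq dR$ we obtain
\begin{equation}\label{eq:Numerics}
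r_d(R)\geq2r'+c\qquad\text{and}\qquad c-Rt\geq t^2(w-R).
\end{equation}

Write $x=(y,z)$, where $y=x^1\in\CC^m$ and $z\in\CC^{n-m}$ consists of the
other coordinates. The grid factors accordingly as $A'\times A''$. Let $E$
be the set of $r_d(R)$-regular common zeros in it, and let
$E_z:=\{y\mid(y,z)\in E\}$.

\subsection{Repeating a block}
Put $L:=N^{1/t}$ and $M:=N/L$. Apply Lemma~\ref{lm:Boxes} to $A'$ with
$\rho=\lfloor\sqrt M\rfloor$. This gives $O(M^m)$ boxes, each of which
intersects $A'$ in an $O(L)$-grid.

At each point of $E_z$, the polynomials $F_i(\cdot,z)$ have linearly
independent differentials. Hence $E_z$ lies in a union of components of
dimension $m-R$ of their zero set, and this union has degree at most
$\Delta^R$. So $E_z$ meets $O(M^{m-R})$ boxes. By H\"older's inequality,
\begin{equation}\label{eq:Holder}
|E|^t=\Bigl(\sum_{z,Q}|E_z\cap Q|\Bigr)^t
\ll\bigl(N^{n-m}M^{m-R}\bigr)^{t-1}\,\Sigma,
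\qquad \Sigma:=\sum_{z,Q}|E_z\cap Q|^t,
\end{equation}
where $z$ runs through $A''$ and $Q$ through the boxes.

The number $\Sigma$ counts the pairs $(\by,z)$ in which
$\by=(y_1,\dots,y_t)$ is a tuple of points of $E_z$ lying in a common box.
To any $\by\in(\CC^m)^t$ we attach the system $F^\by$ of the $Rt$
polynomials
\[ z\mapsto F_i(y_j,z),\qquad i\in[R],\ j\in[t]. \]
We give the $(i,j)$-th polynomial the order $d_i-1$, and we use the blocks
$I_2,\dots,I_d$. The orders add up to $t(w-R)$. Write
$\Sigma=\Sigma_{\mathrm{reg}}+\Sigma_{\mathrm{irr}}$, according to whether
or not $z$ is $r'$-regular for $F^\by$.

\subsection{Regular pairs}
There are $O(M^mL^{mt})$ tuples $\by$ of points of $A'$ in a common box.
The constant in the induction hypothesis is the same for all the systems
$F^\by$. Therefore
\begin{equation}\label{eq:Reg}
\Sigma_{\mathrm{reg}}\ll M^mL^{mt}N^{n-m-\theta t(w-R)}.
\end{equation}

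\subsection{Irregular pairs}
For the remaining pairs we fix $z$ and vary $\by$.

\begin{lm}\label{lm:Irregular}
Fix $z$. Let $B_z$ be the set of $\by\in(\CC^m)^t$ such that every
$(y_j,z)$ is $r_d(R)$-regular for $F$, while $z$ is not $r'$-regular for
$F^\by$. Then $B_z$ is empty or has codimension at least $c-Rt$.
\end{lm}

\begin{proof}
Write $D'_e$ for the mixed derivative with respect to the blocks
$I_2,\dots,I_{e+1}$. If $\by\in B_z$, then there are an $e\in[d-1]$ and a
nonzero array $\lambda=(\lambda_{ij})$, supported on the indices with
$d_i\geq e+1$, such that
\begin{equation}\label{eq:Low}
S\Bigl(\sum_{i,j}\lambda_{ij}D'_eF_i(y_j,z)\Bigr)\leq r'.
\end{equation}
Fix $e$ and $\lambda$, and choose $j$ such that the column
$(\lambda_{ij})_i$ is nonzero. Fix all entries of $\by$ other than $y_j$,
and let $\Psi(y_j)$ be the tensor in~\eqref{eq:Low}. Then
\[ d\Psi(y_j)=\sum_i\lambda_{ij}D_{e+1}F_i(y_j,z). \]
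If $(y_j,z)$ is $r_d(R)$-regular, then this tensor has strength greater
than $2r'+c$, by~\eqref{eq:Numerics}. So Lemma~\ref{lm:Derivative} confines
$y_j$ to a set of codimension greater than $c$. Hence the $\by\in B_z$ that
satisfy~\eqref{eq:Low} for the given $e$ and $\lambda$ form a set of
codimension greater than $c$. Finally, $\lambda$ ranges over a space of
dimension at most $Rt$, and $e$ over a finite set.
\end{proof}

Apply Lemma~\ref{lm:SZ} to $B_z$ and the $O(L)$-grid $(A'\cap Q)^t$, and
sum over $z$ and $Q$. Since $L^t=N$, the second inequality
in~\eqref{eq:Numerics} gives
\begin{equation}\label{eq:Irr}
\Sigma_{\mathrm{irr}}\ll N^{n-m}M^mL^{mt-(c-Rt)}
\leq M^mL^{mt}N^{n-m-t(w-R)}.
\end{equation}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:System}]
Insert \eqref{eq:Reg} and~\eqref{eq:Irr} into~\eqref{eq:Holder}, and use
$ML=N$. The result is
\[ |E|^t\ll N^{nt}\,M^{-R(t-1)}\,N^{-\theta t(w-R)}. \]
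As $M^{t-1}=N^{\theta t}$, the right-hand side equals $N^{t(n-\theta w)}$.
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Poly}]
Take $t:=\lceil2d/\eps\rceil\leq3d/\eps$, so that $\theta d\geq d-\eps$.
Define $s_1:=r_d(1)$ and $s_{e+1}:=2s_e+d$. Then
\[ s_d\leq2^ds_1\leq2^dd^2(6d/\eps)^{d+1}\leq r(d,\eps). \]
Give $f$ the order $d$. By Theorem~\ref{thm:System}, the grid contains
$O(N^{n-d+\eps})$ zeros of $f$ that are $s_1$-regular.

Suppose that $S(D_df(x))>s_d$ but that $x$ is not $s_1$-regular. Let $e$ be
the largest index with $S(D_ef(x))\leq s_e$. Then $e<d$ and
$S(D_{e+1}f(x))>2s_e+d$. Apply Lemma~\ref{lm:Derivative} to $D_ef$ as a
function of $x^{e+1}$, with the other coordinates fixed. It shows that such
points $x$ lie in a set of codimension greater than $d$. By
Lemma~\ref{lm:SZ}, the grid contains $O(N^{n-d})$ of them.
\end{proof}

\section{Proof for holomorphic functions}\label{sec:Holo}

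In this section we prove Theorem~\ref{thm:Holo}. All manifolds are
non-empty, locally closed complex submanifolds. A function is {\em singular
along} a manifold if it vanishes there together with all its first partial
derivatives.

\subsection{From envelopes to bounded strength}

\begin{proof}[Proof of Theorem~\ref{thm:Holo}(a)]
Fix $x_0\in\Omega$ and put $\sigma:=\tau(x_0)$. Near $(x_0,\sigma)$ we can
write
\[ G(x,\tau)-G(x,\sigma)=\sum_{i=1}^c(\tau_i-\sigma_i)H_i(x,\tau), \]
where $H_i(x_0,\sigma)=\frac{\partial G}{\partial\tau_i}(x_0,\sigma)=0$.
Substituting $\tau=\tau(x)$ shows that $\phi$ is the sum of the split
function $G(\cdot,\sigma)$ and $c$ products of two functions that vanish at
$x_0$. The operator $D_d$ kills split functions. By the Leibniz rule, each
product contributes at most $2^d-2$ terms of the form~\eqref{eq:Decomp} to
$D_d\phi(x_0)$.
\end{proof}

\subsection{Differences}
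For part (b) we may assume that $\Omega$ is a polydisc. Introduce a second
copy $\xi^k$ of each block of variables $x^k$, and let $\Delta_k\psi$ be
$\psi$ minus the function obtained from $\psi$ by substituting $\xi^k$ for
$x^k$. For $h_k\in V_k$, let $\partial_{h_k}$ denote the derivative with
respect to $x^k$ in the direction $h_k$. Operators belonging to different
blocks commute. For $k=0,\dots,d$ define
\[
g_k(x,\xi^1,\dots,\xi^k,h_{k+1},\dots,h_d):=
\Delta_1\cdots\Delta_k\,\partial_{h_{k+1}}\cdots\partial_{h_d}\phi .
\]
Thus $g_0$ is the multilinear form $D_d\phi(x)$ evaluated at
$h=(h_1,\dots,h_d)$. Call a manifold in the domain of $g_k$ {\em dominant}
if its projection to the $x$-space $\Omega$ is a submersion.

\begin{lm}\label{lm:Start}
If $S(D_d\phi(x))\leq s$ on $\Omega$, then $g_0$ is singular along a
dominant manifold of codimension at most $2s$.
\end{lm}

\begin{proof}
For each choice of the sets $J_i$, consider the analytic set of all
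$(x,a,b)$ with $D_d\phi(x)=\sum_ia_i\otimes b_i$. These sets are countable
unions of manifolds, and their projections cover $\Omega$. By Sard's
theorem, one of the manifolds submerses to $\Omega$ at some point. So,
after shrinking $\Omega$, we have
\[ g_0(x,h)=\sum_{i\leq s}a_i(x,h)\,b_i(x,h), \]
where $a_i,b_i$ are holomorphic in $x$ and homogeneous of positive degree
in $h$. The function $g_0$ and its first derivatives vanish on the common
zero set of the $a_i$ and $b_i$. Each fibre of this set over $\Omega$
contains $h=0$ and therefore has codimension at most $2s$. Partition the
set into countably many manifolds on which the projection has constant
rank. Those whose fibres have codimension at most $2s$ still cover
$\Omega$, so one of them is dominant.
\end{proof}

\subsection{Integrating one block}

\begin{lm}\label{lm:Step}
If $g_{k-1}$ is singular along a dominant manifold $Z$ of codimension $c$,
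then $g_k$ is singular along a dominant manifold of codimension at most
$2c$.
\end{lm}

\begin{proof}
Write $u:=x^k$, $u':=\xi^k$, and $v:=h_k$, and let $y$ consist of all the
other variables. With
$g(u,y):=\Delta_1\cdots\Delta_{k-1}\partial_{h_{k+1}}\cdots\partial_{h_d}\phi$
we have
\[ g_{k-1}=\partial_vg(u,y)\qquad\text{and}\qquad g_k=g(u,y)-g(u',y). \]
After shrinking $Z$, the projection $(u,y,v)\mapsto(u,y)$ is a submersion
from $Z$ onto a manifold $W$. Let $c_1$ be the codimension of $W$. The
fibres of $Z\to W$ then have codimension $c-c_1$ in $V_k$.

Since the derivatives of $g_{k-1}$ with respect to $v$ vanish on $Z$, we
have $\nabla_ug=0$ on $W$. Since its derivatives with respect to $y$ vanish
on $Z$, the fibre of $Z$ over $(u,y)\in W$ lies in the kernel of the linear
map $v\mapsto\partial_v\nabla_yg(u,y)$. So this kernel has codimension at
most $c-c_1$. Consider the map
\[ \pi(u,y):=\bigl(y,\ \nabla_yg(u,y),\ g(u,y)\bigr) \]
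on $W$. Its differential kills every tangent vector to $W$ of the form
$(v,0)$ with $v$ in the kernel just described. Hence
$\dim\ker d\pi\geq\dim V_k-c$. After shrinking $W$, the map $\pi$ is a
submersion onto a manifold. Then
\[ Z':=\{(u,u',y)\mid (u,y),(u',y)\in W,\ \pi(u,y)=\pi(u',y)\} \]
is a manifold of dimension at least $\dim W+\dim V_k-c$. Its codimension is
therefore at most $c_1+c\leq2c$. It submerses to $W$, and $W$ submerses to
$\Omega$, so $Z'$ is dominant. On $Z'$, the function $g_k$ and its
derivatives with respect to $y$ vanish by the definition of $\pi$. Its
derivatives with respect to $u$ and $u'$ vanish because $\nabla_ug=0$ on
$W$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:Holo}(b)]
By Lemmas~\ref{lm:Start} and~\ref{lm:Step}, the function $g_d(x,\xi)$ is
singular along a dominant manifold $Z$ of codimension $c\leq2^{d+1}s$. Put
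\[ G(x,\xi):=\phi(x)-g_d(x,\xi). \]
This is a signed sum of $2^d-1$ copies of $\phi$, in each of which at least
one block $x^k$ has been replaced by $\xi^k$. So $G(\cdot,\xi)$ is split.
On $Z$ we have $G=\phi$ and $\nabla_\xi G=0$.

Choose $(x_0,\xi_0)\in Z$. The fibre of $Z$ over $x_0$ has codimension $c$
in the $\xi$-space. Let $P$ be an affine subspace of dimension $c$ that
meets this fibre transversally at $\xi_0$. By the implicit function
theorem, $Z\cap(\Omega\times P)$ is near $(x_0,\xi_0)$ the graph of a
holomorphic map $x\mapsto\tau(x)\in P$. The restriction of $G$ to
$\xi\in P$, together with this map, exhibits $\phi$ as an envelope with $c$
parameters near $x_0$.
\end{proof}

\section{Proof for varieties}\label{sec:Variety}

Put $r:=r(d,\eps)$ and $c:=2^{d+1}(r+2^d)$.

\subsection{Hypersurfaces}

\begin{lm}\label{lm:Hyper}
Let $f(x_0,x_1,\dots,x_m)$ be an irreducible polynomial that involves
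$x_0$, let $H$ be its zero set, and choose blocks in $[m]$. If
\[ H_{\mathrm{low}}:=\{x\in H\mid S(D_df(x))\leq r\} \]
is Zariski-dense in $H$, then some local branch of $x_0$, as a function of
$x_1,\dots,x_m$, is an envelope with at most $c$ parameters.
\end{lm}

\begin{proof}
The set $H_{\mathrm{low}}$ is constructible, so it contains a non-empty
Zariski-open subset of $H$. Near a point of that subset where
$\partial f/\partial x_0\neq0$, the hypersurface is a graph $x_0=\phi$, and
$x_0-\phi=uf$ for a holomorphic function $u$. Apply $D_d$ to this identity
at a point of $H$. The left-hand side gives $-D_d\phi$. The right-hand side
gives $u\,D_df$, the term $f\,D_du=0$, and $2^d-2$ tensors of strength at
most one. So $S(D_d\phi)\leq r+2^d$ on an open set, and
Theorem~\ref{thm:Holo}(b) applies.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:Variety}]
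We use induction on $m$, and we may assume that $X$ is irreducible. If $X$
is $(d,c)$-special, which is always so for $m=0$, then take
$X^{\mathrm{sp}}:=X$.

Otherwise, choose $I$, $j$, and blocks in $I$ for which the defining
condition fails. Let $\pi\colon X\to\CC^{I\cup\{j\}}$ be the projection.
The closure $H$ of its image is an irreducible hypersurface of degree at
most $\Delta$ whose equation involves $x_j$, and $\pi$ is generically
finite. By Lemma~\ref{lm:Hyper}, the set $H_{\mathrm{low}}$ is not dense in
$H$. Let $X'$ be the closure of the set of $x\in X$ for which
$\pi(x)\in H_{\mathrm{low}}$ or the fibre $\pi^{-1}(\pi(x))$ is infinite.
Then $\dim X'<m$.

Every irreducible variety of degree at most $\Delta$ in $\CC^n$ is the zero
set of polynomials of degree at most $\Delta$. So all these sets are fibres
of finitely many constructible families. By Lemma~\ref{lm:SZ}, the degree
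of $X'$ and the sizes of the finite fibres of $\pi$ are bounded in terms of
$n,\Delta,d,\eps$.

The map $\pi$ sends $(X\setminus X')\cap A$ into the intersection of
$H\setminus H_{\mathrm{low}}$ with an $N$-grid in $\CC^{m+1}$. By
Theorem~\ref{thm:Poly}, this intersection has $O(N^{m+1-d+\eps})$ points,
and hence so does $(X\setminus X')\cap A$. Now apply the induction
hypothesis to $X'$ and put $X^{\mathrm{sp}}:=(X')^{\mathrm{sp}}$.
\end{proof}

\begin{re}\label{re:Explicit}
The proof shows that Theorem~\ref{thm:Variety} holds with
\[ c=(96d/\eps)^{d+1}. \]
We do not know whether a bound polynomial in $d$ and $1/\eps$ is possible.
\end{re}

\begin{re}
Lemma~\ref{lm:Boxes} uses the topology of $\CC$, so our proof is confined
to characteristic zero. The Szemer\'edi--Trotter theorem has recently been
extended to all fields \cite{Lewko}. It is natural to ask whether
Theorem~\ref{thm:Poly} holds over $\mathbb{F}_p$ for $N\leq p^{1/d}$; we
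have not been able to prove this.
\end{re}

\section{Proof of the applications}\label{sec:Appl}

Again put $r:=r(d,\eps)$.

\begin{proof}[Proof of Corollary~\ref{cor:Sums}]
Let $f:=g(u_1)+\dots+g(u_m)-b$, and let the $k$-th block consist of the
$k$-th coordinates of $u_1,\dots,u_m$. Then $D_df$ is the diagonal tensor
with entries $\gamma(u_1),\dots,\gamma(u_m)$, where
$\gamma:=\partial_1\cdots\partial_dg$. The strength of a diagonal tensor is
its number of nonzero entries \cite{Naslund}. So $S(D_df)>r$ unless at
least $d$ of the numbers $\gamma(u_i)$ vanish. The latter happens on a
variety of codimension at least $d$, which contains $O(|A|^{dm-d})$ grid
points by Lemma~\ref{lm:SZ}. Theorem~\ref{thm:Poly} bounds the number of
remaining solutions. The assertion about the sumset follows by summing over
$b$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Doubling}]
Let $f_\delta$ be the leading form of $f$, and let $\sigma\geq r+d$ be the
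codimension of $\{\nabla f_\delta=0\}$. Write $\nabla^df(x)$ for the
$d$-linear form of all $d$-th derivatives of $f$ at $x$. We first show that
\[ B:=\{x\in\CC^n\mid S(\nabla^df(x))\leq r\} \]
has codimension at least $d$, by the diagonal argument of \cite{Birch}. Put
\[
Z(f):=\{(x,h_1,\dots,h_{d-1})\in(\CC^n)^d\mid
\nabla^df(x)(h_1,\dots,h_{d-1},\cdot)=0\}.
\]
The set $Z(f_\delta)$ is a cone. Since $\delta\geq d$, Euler's identity
shows that it meets the diagonal copy of $\CC^n$ exactly in
$\{\nabla f_\delta=0\}$. So it has codimension at least $\sigma$. It
contains the cone at infinity of $Z(f)$, and hence $Z(f)$ also has
codimension at least $\sigma$.

For $x\in B$, decompose $\nabla^df(x)$ as in~\eqref{eq:Decomp}, with the
last tensor factor always belonging to $b_i$. The fibre of $Z(f)$ over $x$
contains the common zeros of the forms $a_i$, so it has codimension at most
$r$. It follows that $B$ has codimension at least $\sigma-r\geq d$.

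Now consider $F(x^1,\dots,x^d):=f(x^1+\dots+x^d)$, a polynomial in $d$
blocks of $n$ variables. We have $D_dF=\nabla^df(x^1+\dots+x^d)$. By
Theorem~\ref{thm:Poly} and Lemma~\ref{lm:SZ}, the polynomial $F$ has
$O(N^{nd-d+\eps})$ zeros on any $N$-grid. Let $A':=A-A-\dots-A$, with $d$
copies of $A$. The Pl\"unnecke--Ruzsa inequality \cite[Section 6.5]{TaoVu}
gives $|A'|\leq K^d|A|$, so we can take $N:=K^d|A|$. Each zero of $f$ in
$A^n$ yields $|A|^{n(d-1)}$ zeros of $F$ in $(A')^n\times(A^n)^{d-1}$, and
different zeros of $f$ yield different zeros of $F$. Dividing by
$|A|^{n(d-1)}$ gives the result.
\end{proof}

\end{document}
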